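\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\epsilon}
\newcommand{\cN}{{\cal N}}
\newcommand{\cD}{{\cal D}}
\begin{document}
\title{An Eulerian-Lagrangian Local Theory for Incompressible Fluids Below Lipschitz Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
An ideal fluid filling the torus $({\mathbf R}/2\pi{\mathbf Z})^3$ moves according to the Euler equations
\begin{equation}
\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \nabla\cdot u=0,\qquad u(\cdot,0)=\phi, \label{e}
\end{equation}
with a periodic pressure $p$. Constantin (\cite{con}) recast them as a closed system for the inverse $A$ of the flow map,
\begin{equation}
\partial_tA+u\cdot\nabla A=0,\qquad u={\mathbf P}\{(\nabla A)^*\phi(A)\},\qquad A(x,0)=x, \label{av}
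\end{equation}
where ${\mathbf P}$ is the Leray projector. He proved local existence and uniqueness for $\phi\in C^{1,\mu}$, $0<\mu<1$. The same system was later solved in Sobolev spaces (\cite{pr}). For (\ref{e}) the hypothesis has been lowered to the Besov space $B^1_{\infty,1}$ (\cite{pp}) and to a critical Campanato space (\cite{cw}). All these spaces consist of Lipschitz fields, and the problem is ill posed in $C^1$ (\cite{bl}).

One can go further by distinguishing between directions. The theories of striated regularity (\cite{che}, \cite{ser}, \cite{gsr}, \cite{bk}) and of conormal regularity (\cite{ak}) ask for little smoothness across a family of surfaces, but the velocity is still Lipschitz. Much rougher solutions are known for explicit shear flows (\cite{bt}) and for analytic vortex sheets (\cite{ssbf}). Thin vortex layers exist for a time independent of their thickness (\cite{bp}, \cite{cls}). The work closest to ours is that of Enciso, Fern\'andez and Meyer (\cite{efm2}, \cite{efm3}). They build thin layers out of almost parallel analytic sheets, and they observe that analyticity is needed only along the sheets. Constantin, Kukavica and Vicol (\cite{ckv}) showed, for classical solutions, that analyticity in one direction persists in Lagrangian variables and can be lost in Eulerian ones.

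In this paper we drop the Lipschitz condition and determine what has to replace it. Suppose that $\phi$ has modulus of continuity $\vr$, which may be anything from log-Lipschitz down to $\vr=1$, that is, no continuity at all. We prove local existence and uniqueness if, along the leaves of some foliation by graphs, the part of $\phi$ with frequency $k$ has size
$$
\exp\{-\lambda\,k\,\vr(1/k)\}\qquad\mbox{for some }\lambda>0
$$
(Theorem 1). No symmetry or smallness is assumed, and the vorticity need not be a measure. We also prove that the exponent $k\vr(1/k)$ is optimal (Theorem 2). Three cases show the range of the result.
\begin{itemize}
\item For log-Lipschitz velocities any power decay in $k$ suffices. This class contains every $C^{1,\mu}$ and also fields with unbounded vorticity.
\item For $C^\alpha$ velocities, $0<\alpha<1$, the threshold is Gevrey regularity of order $1/(1-\alpha)$ along the leaves, and the endpoint is included.
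\item For bounded measurable velocities the threshold is analyticity along the leaves.
\end{itemize}
Heuristically, $k\vr(1/k)$ is the largest Kelvin-Helmholtz growth rate at frequency $k$. The index $1/(1-\alpha)$ is the one found by Colombini, De Giorgi and Spagnolo (\cite{cds}) for wave equations with coefficients that are H\"older continuous in time.

\section{Description by Material Surfaces}
We keep one Lagrangian label and two Eulerian coordinates. Such variables are classical for stratified fluids, where they are called isopycnal (see \cite{fra}). In this section $u$ is smooth.

Let $Z$ be transported by $u$, with $Z-x_3$ periodic and $\partial_3Z>0$. The basic example is $Z=A^3$. The level sets $Z=z$, which we call leaves, are graphs $x_3=\eta(y,z,t)$ over $y=(x_1,x_2)$. Put
$$
\Psi(y,z)=(y,\eta),\qquad h=\partial_z\eta,\qquad \nu=(-\nabla_y\eta,1),
$$
$$
U=u\circ\Psi=(v,w),\qquad Q=(\nabla p)\circ\Psi,
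$$
where $v=(v^1,v^2)$. The indices $i,j$ run over $1,2$ and are summed when repeated. The derivatives $\partial_i$ are taken at fixed $z$, and $\nabla\eta=(\nabla_y\eta,h)$. We also write
$$
N=\nu\cdot U,\qquad g_i=\nu\cdot\partial_iU,\qquad D=\partial_t+v\cdot\nabla_y .
$$
The chain rule reads
\begin{equation}
(\nabla f)\circ\Psi=\left((\nabla_y,0)+h^{-1}\nu\,\partial_z\right)(f\circ\Psi). \label{chain}
\end{equation}
The transport of $Z$ is equivalent to
\begin{equation}
\partial_t\eta=N, \label{kin}
\end{equation}
and it turns the material derivative into $D$. Incompressibility takes the two equivalent forms
\begin{equation}
\nu\cdot\partial_zU=-h\,\partial_iv^i,\qquad \partial_zN=-\partial_i(hv^i). \label{inc}
\end{equation}
Differentiating (\ref{kin}) and using (\ref{inc}) and (\ref{e}) we get
\begin{equation}
D\partial_i\eta=g_i,\qquad Dh=-h\,\partial_iv^i,\qquad DU=-Q. \label{sys}
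\end{equation}
The increments $\delta_bf=f(\cdot+b)-f$, $b\in{\mathbf R}^3$, obey
\begin{equation}
D\delta_bU=-\delta_bQ-\delta_bv\cdot(\nabla_yU)(\cdot+b). \label{incr}
\end{equation}
For a number $r$, $\delta_r$ denotes the increment in $z$.

Derivatives of $U$ across the leaves enter these equations only through the pressure. By (\ref{chain}) and (\ref{inc}), the identity $-\Delta p={\rm tr}(\nabla u)^2$ becomes
\begin{equation}
-h\,(\Delta p)\circ\Psi=F,\qquad F=2g_i\,\partial_zv^i+h\left\{\partial_iv^j\partial_jv^i+(\partial_iv^i)^2\right\}. \label{F}
\end{equation}
It is convenient to regard vectors as imaginary quaternions, with units $e_1,e_2,e_3$. The operator $\cD=e_1\partial_{x_1}+e_2\partial_{x_2}+e_3\partial_{x_3}$ sends a vector field $q$ to $-\nabla\cdot q+\nabla\times q$, so $\cD\nabla p=-\Delta p$. With $\cD_y=e_i\partial_i$ and $\nu^{-1}=-\nu/|\nu|^2$ this gives
\begin{equation}
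\partial_zQ+h\,\nu^{-1}\cD_yQ=\nu^{-1}F,\qquad \int hQ\,dydz=0. \label{dirac}
\end{equation}
We will need one more identity. Since $g_i=\partial_iN+v^j\partial_i\partial_j\eta$, it follows from (\ref{inc}) that
\begin{equation}
\partial_zg_i=\partial_i\partial_j\eta\,\partial_zv^j-H_i,\qquad H_i=\partial_i(h\,\partial_jv^j)+\partial_jh\,\partial_iv^j. \label{dg}
\end{equation}
The matrix that multiplies $\partial_zv$ here is symmetric. This will allow us to integrate $F$ in $z$ with no smoothness of $v$ in $z$.

\section{The Layered Formulation}
A {\it modulus} is a nondecreasing function $\vr:(0,\infty)\to(0,1]$ such that $\vr(r)/r$ is nonincreasing and $\vr(r)=1$ for $r\ge1$. It need not tend to zero at the origin. We set
$$
\|f\|_\vr=\|f\|_\infty+\sup_{b\ne0}\frac{\|\delta_bf\|_\infty}{\vr(|b|)},\qquad M(k)=k\,\vr(1/k).
$$
Thus $M$ is nondecreasing, $M(k)/k$ is nonincreasing, and $1\le M(k)\le k$ for $k\ge 1$. We call $\vr$ {\it admissible} in either of two cases:
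$$
{\rm (L)}\quad \vr(r)=r\log(e/r)\ \mbox{ for }r\le1;\qquad\quad
{\rm (R)}\quad \lim_{k\to\infty}\frac{M(k)}{\log k}=\infty .
$$

Fix a smooth radial $\chi$ on ${\mathbf R}^2$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For $k=1,2,4,\dots$ let $S_k$ be the Fourier multiplier $\chi(\xi/k)$, acting {\it in the variable $y$ only}, and let $S_k=0$ for $k<1$. Put $\Delta_k=S_k-S_{k/2}$ and denote its symbol by $\chi_k$. Frequencies $k,l,l'$ that index these operators are always dyadic.

A bounded divergence free field $u$ is {\it layered}, with constants $\lambda,B>0$, if there is a Lipschitz function $\eta$, with $\eta-z$ periodic, such that
\begin{equation}
h\ge B^{-1},\qquad \|\Delta_k\nabla\eta\|_\infty+\|\Delta_kU\|_\vr\le Be^{-\lambda M(k)}\quad\mbox{for all }k. \label{lay}
\end{equation}
A {\it layered solution} is a weak solution $u\in C([0,T];L^2)$ of (\ref{e}) that satisfies (\ref{lay}) at every time with fixed constants, for a function $\eta$ that is Lipschitz in $(y,z,t)$ and obeys (\ref{kin}).

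The simplest initial data have flat leaves, $\eta=z$. The condition is then
\begin{equation}
\|\Delta_k\phi\|_\vr\le Be^{-\lambda M(k)}. \label{flat}
\end{equation}
In case (L) the right side is $B(ek)^{-\lambda}$. Every $\phi\in C^{1,\mu}$ qualifies, because $\|\Delta_k\phi\|_{C^1}\le Ck^{-\mu}$. For $\vr(r)=r^\alpha$, $0\le\alpha<1$, we have $M(k)=k^{1-\alpha}$, and (\ref{flat}) is the Fourier form of the Gevrey condition
$$
\|\partial_y^\gamma\phi\|_{C^\alpha}\le C^{|\gamma|+1}(|\gamma|!)^{\frac1{1-\alpha}},
$$
with $C^0$ read as $L^\infty$. For example, one may add to any real analytic divergence free field the field $f(x_3)(-\partial_2\psi,\partial_1\psi,0)$, where $\psi(x)$ is real analytic and $f$ is arbitrary with $\|f\|_\vr<\infty$.

\section{Local existence}
\begin{thm}
Let $\vr$ be admissible and let $\phi$ be layered, with leaves $\eta_0$ and constants $\lambda_0,B_0$. There are $T,\lambda,B>0$, depending only on $\vr,\lambda_0,B_0$, for which the following hold.

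(i) There is a layered solution on $[0,T]$, with constants $\lambda,B$, such that $u(0)=\phi$ and $\eta(0)=\eta_0$. It is a limit of smooth solutions in $C([0,T];L^2)$, and so it conserves energy.

(ii) Two layered solutions with the same initial velocity have the same velocity as long as both exist. In case {\rm (L)} uniqueness holds among all uniformly log-Lipschitz solutions.

(iii) If $\vr(r)\le Cr^\alpha$ with $\alpha>1/2$, then (\ref{av}) has a solution $A$ with velocity $u$ and $\sup_{t\le T}\|A-x\|_\vr<\infty$.

(iv) If moreover $\phi\in C^{1,\mu}$, then $u$ and $A-x$ are bounded in $C^{1,\mu}$ on the whole interval $[0,T]$.
\end{thm}
The condition $\alpha>1/2$ serves to give a meaning to the product in (\ref{av}). Case (L) contains the $C^{1,\mu}$ existence and uniqueness of \cite{con}, with a time that does not depend on the maximum of the vorticity. In (iv) we assert boundedness rather than continuity in time, because the solution $A=x-t(1,f(x_1-t),0)$ need not be continuous in the $C^{1,\mu}$ norm.

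We estimate smooth solutions in norms with an exponential weight that decreases in time, a standard device in Gevrey theory (\cite{lo}). The first five propositions do not involve time. In them $\vr$ is any modulus with
\begin{equation}
M(k)\le C_0(k/l)^\beta M(l)\qquad\mbox{for all real }1\le l\le k, \label{gr}
\end{equation}
where either $\beta=1$ or $0<\beta\le1/20$. Every modulus satisfies this with $\beta=1$, and the modulus (L) satisfies it with every $\beta>0$. We set $s=20\beta$.

Choose $\psi\ge0$ in $C_0^\infty(1,2)$ with integral one, and define
$$
m(\xi)=\int M(\theta\langle\xi\rangle)\psi(\theta)\,d\theta,\qquad\langle\xi\rangle=(1+|\xi|^2)^{1/2}.
$$
The monotonicity of $M$ and of $M(k)/k$ gives, for $0\le\theta\le1$,
\begin{equation}
m(\xi+\theta\zeta)\le m(\xi)+m(\zeta),\quad m(\xi)\ge M(\langle\xi\rangle),\quad
|\partial^\gamma m(\xi)|\le C_\gamma\frac{M(\langle\xi\rangle)}{\langle\xi\rangle^{|\gamma|}}. \label{m}
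\end{equation}
We write $m$ also for the multiplier in $y$. For $0\le\sigma\le1$ put
$$
\Delta_k^\sigma=e^{\sigma m}\Delta_k,\qquad |f|_k=\|\Delta_k^\sigma f\|_\infty,\qquad
\|f\|_{s',n}=\sup_k\frac{k^{s'}}{M(k)^n}|f|_k,
$$
$$
[f]_n=\|f\|_{s,n}+\sup_{b\neq0}\frac{\|\delta_bf\|_{s,n}}{\vr(|b|)},\qquad
\cN_n(\eta,U)=\|\nabla\eta\|_{s,n}+[U]_n .
$$
The index $n$ counts the factors of $M$ that have been lost. We use these norms only when $\sigma=0$ or $M$ is bounded, so they are finite on smooth functions. Constants may depend on $\beta$, on $C_0$ and on the number $R$ below. They do not depend on $\sigma$, or otherwise on $\vr$. The words ``$\sigma$ small'' refer to a threshold with the same dependence.

\begin{prop}
Let $n\in\{0,1,2\}$ and $s/2\le s'\le s$.

(a) $\|fg\|_{s',n}\le C\|f\|_{s',n}\|g\|_{s',n}$ and $\|\nabla_yf\|_{s,1}\le C[f]_0$.

(b) For every $K\ge1$,
$$
\frac{k^s}{M(k)^n}\|\Delta_k^\sigma(fg)-f\Delta_k^\sigma g\|_\infty\le
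C\|f\|_{s,0}\Big\{(\sigma+K^{-\beta})\|g\|_{s,n}+K^s\max_{l\le K}|g|_l\Big\}.
$$

(c) If $f\ge1/R$, $\|f\|_{s,0}\le R$ and $\sigma$ is small, then $\|1/f\|_{s,0}\le C$.

(d) For $0\le\sigma'\le\sigma$,
$$
\|\Delta_k^{\sigma'}(v\cdot\nabla_yf)-S_{k/16}v\cdot\nabla_y\Delta_k^{\sigma'}f\|_\infty
\le C\frac{M(k)}{k^s}e^{-c(\sigma-\sigma')M(k)}[v]_0\|f\|_{s,0}.
$$
\end{prop}
{\bf Proof.} We treat the weights as bilinear multipliers, in the spirit of \cite{bms}. A symbol supported in a fixed ball of ${\mathbf R}^2$ or ${\mathbf R}^4$ has a kernel whose $L^1$ norm is bounded by a constant times the $C^3$ norm of the symbol. That $L^1$ norm is unchanged by linear changes of variables. Let $\tilde\chi_k$ be a smooth cutoff at scale $k$, equal to one on the support of $\chi_k$ and supported in $k/3\le|\xi|\le3k$ (in $|\xi|\le3$ if $k=1$). Applying this remark to $\tilde\chi_ke^{\pm\theta m}$ we get, for $\theta\ge0$,
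\begin{equation}
\begin{split}
\|e^{-\theta m}\Delta_kf\|_\infty&\le Ce^{-c\theta M(k)}\|\Delta_kf\|_\infty,\\
\|e^{\theta m}\Delta_kf\|_\infty&\le Ce^{C\theta M(k)}\|\Delta_kf\|_\infty .
\end{split}\label{b1}
\end{equation}
Next we claim that
\begin{equation}
|\Delta_lf\,\Delta_{l'}g|_k\le CM(l)^3|f|_l|g|_{l'}\qquad\mbox{for }l\le l'. \label{b2}
\end{equation}
Let $E_\theta=m(\xi+\theta\zeta)-m(\xi)-m(\zeta)$, which is nonpositive by (\ref{m}). The symbol acting on $\Delta_l^\sigma f$ and $\Delta^\sigma_{l'}g$ is
$$
\chi_k(\xi+\zeta)\tilde\chi_l(\zeta)\tilde\chi_{l'}(\xi)e^{\sigma E_1}.
$$
It suffices to show that the derivatives of $E_1$ in the variables $\zeta/l$ and $(\xi+\zeta)/k$ are $O(M(l))$. If $l\ge l'/8$ then $k\le Cl$, and this holds for each of the three terms of $E_1$. If $l\le l'/16$ then $k$ is comparable to $l'$. We write $m(\xi+\zeta)-m(\xi)=\int_0^1\zeta\cdot\nabla m(\xi+\theta\zeta)d\theta$ and use $lM(l')/l'\le M(l)$. This proves (\ref{b2}).

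For $l\le k/16$ the commutator $\Delta_k^\sigma(\Delta_lf\,g)-\Delta_lf\,\Delta_k^\sigma g$ has the symbol
$$
\tilde\chi_l(\zeta)\int_0^1\frac d{d\theta}\left\{\chi_k(\xi+\theta\zeta)e^{\sigma E_\theta}\right\}d\theta ,
$$
which is supported in $k/4\le|\xi|\le4k$. The same argument applies to it, and the derivative in $\theta$ supplies an extra factor $(l/k)(1+\sigma M(k))$. For $l\ge k/8$ we use (\ref{b2}), noting that $\Delta_k(\Delta_lf\Delta_{l'}g)=0$ if $l'>32l$. Altogether,
\begin{equation}
\begin{split}
\|\Delta_k^\sigma(fg)&-S_{k/16}f\,\Delta_k^\sigma g\|_\infty\le
C\sum_{l\ge k/8}|f|_l\sum_{l'\le32l}M(l')^3|g|_{l'}\\
&+C(1+\sigma M(k))\max_{k/4\le l'\le4k}|g|_{l'}\sum_{l\le k/16}\frac lkM(l)^3|f|_l .
\end{split}\label{b3}
\end{equation}

The product bound in (a) follows by summing (\ref{b2}). Only $l'\ge k/8$ contributes, and by (\ref{gr})
$$
\sum_ll^{-s'}M(l)^5\le C,\qquad \sum_{l'\ge k/8}l'^{-s'}M(l')^n\le Ck^{-s'}M(k)^n .
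$$
For $k\ge2$ the kernel of $\tilde\chi_k$ has mean zero, and $\vr(|b|)\le(1+k|b|)\vr(1/k)$. Hence
\begin{equation}
|f|_k\le C\vr(1/k)k^{-s}[f]_0=Ck^{-s-1}M(k)[f]_0 , \label{gain}
\end{equation}
which is trivial for $k=1$. This gives the rest of (a).

For (b) we use (\ref{b3}), the bound $\|f-S_{k/16}f\|_\infty\le Ck^{-s}\|f\|_{s,0}$, and the inequalities $lM(k)/k\le M(l)$ and $l/k\le(l/k)^\beta$ for $l\le k$. They bound the left side of (b) by
$$
C\|f\|_{s,0}\{\sigma\|g\|_{s,n}+\|g\|_{s-\beta,n}\}.
$$
It remains to split the last norm at frequency $K$.

In (c) the norm of $g=1/f$ is finite. Indeed, when $\sigma=0$ or $M$ is bounded, finiteness means membership in the H\"older-Zygmund class of order $s$ in $y$, uniformly in $z$. We apply (b) with $fg=1$ and $n=0$, take $K$ large and $\sigma$ small, and absorb $\|g\|_{s,0}$.

For (d) we use (\ref{b3}) at the level $\sigma'$, with $v$ and $\nabla_yf$ in place of $f$ and $g$. Each term contains a block of frequency at least $k/8$, which yields the exponential by (\ref{b1}). By (\ref{gain}), what remains of the two terms is at most $C[v]_0\|f\|_{s,0}$ times
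$$
\sum_{l\ge k/8}l^{-s}M(l)+k^{-s}M(k)\sum_ll^{-s}M(l)^4\le Ck^{-s}M(k).
$$
This proves Proposition 1. The product bound acts in $y$ alone, so it also holds with $z$ fixed or restricted to an interval.

\medskip
Call $(\eta,u)$ a {\it regular pair} if both are smooth, $\eta-z$ and $u$ are periodic, $\nabla\cdot u=0$, $h\ge1/R$ and $\cN_0(\eta,U)\le R$. Its pressure is defined by $-\Delta p={\rm tr}(\nabla u)^2$. From now on $\sigma$ is small, so that Proposition 1 gives
\begin{equation}
\|\nu^{-1}\|_{s,0}+\|\nabla_yU\|_{s,1}+\|g_i\|_{s,1}\le C. \label{basic}
\end{equation}
Since $\partial_z\nu=-(\nabla_yh,0)$, we also have
\begin{equation}
|\delta_r\nu|_k\le Ck^{-s}\min\{1,kr\}. \label{dnu}
\end{equation}
The main estimate says that the pressure costs only one factor of $M$.

\begin{prop}
For a regular pair, $[Q]_1\le C$. If $\beta=1$, then also
\begin{equation}
|\delta_rQ|\le C(|\delta_rU|+r)\qquad\mbox{pointwise, for }0<r\le1, \label{pt}
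\end{equation}
and two regular pairs satisfy
\begin{equation}
[Q-Q']_1\le C\cN_0(\eta-\eta',U-U'). \label{lip}
\end{equation}
\end{prop}
The right side of (\ref{dirac}) is not bounded in terms of $R$, so we measure it through its integrals over intervals $I$ in $z$:
$$
\|G\|_*=\sup_k\,\sup_{|I|\le1/k}\frac{k^s}{M(k)\vr(|I|)}\Big|\int_IG\,dz\Big|_k .
$$
We will repeatedly use that
\begin{equation}
rM(k)\le\vr(r),\qquad k\vr(r)\le M(k)\qquad\mbox{for }r\le1/k. \label{rk}
\end{equation}
We have
\begin{equation}
\|G\|_*\le\|G\|_{s,2},\qquad\|G\|_{H^{-1}}\le C\|G\|_* . \label{star}
\end{equation}
The first inequality comes from (\ref{rk}). For the second, cut $[0,z]\subset[0,2\pi]$ into $O(k)$ intervals of length at most $1/k$ to estimate the $k$-th block. This shows that $|\int_0^zG|\le C\|G\|_*\sum_kk^{-s}M(k)^2$, and one then integrates by parts in $z$. Proposition 2 rests on the next two statements.

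\begin{prop}
For a regular pair, $\|F\|_*+\|\nu^{-1}F\|_*\le C$. If $\beta=1$, two regular pairs satisfy $\|\nu^{-1}F-\nu'^{-1}F'\|_*\le C\cN_0(\eta-\eta',U-U')$.
\end{prop}
{\bf Proof.} We treat $\nu^{-1}F$; for $F$ one omits the factor $\nu^{-1}$. The second term of (\ref{F}) is covered by (\ref{basic}) and (\ref{star}). Let $I=[z_0,z_0+r]$ with $r\le1/k$, and let $c_i=\nu^{-1}g_i$. We have to prove
\begin{equation}
\Big|\int_Ic_i\,\partial_zv^i\,dz\Big|_k\le Ck^{-s}M(k)\vr(r). \label{goal}
\end{equation}

Suppose first that $\beta=1$. Put $\tilde v=v-v(\cdot,z_0)$, so that $\|\tilde v\|_{s,0}\le R\vr(r)$ on $I$, and let
$$
P=2g_i\tilde v^i-\partial_i\partial_j\eta\,\tilde v^i\tilde v^j .
$$
By (\ref{dg}),
$$
2g_i\,\partial_zv^i=\partial_zP+2H_i\tilde v^i+\partial_i\partial_jh\,\tilde v^i\tilde v^j .
$$
Since $P$ vanishes at $z_0$, we obtain
\begin{equation}
\begin{split}
2\int_Ic_i\,\partial_zv^i\,dz={}&(\nu^{-1}P)(\cdot,z_0+r)\\
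&+\int_I\left\{\nu^{-1}\left(2H_i\tilde v^i+\partial_i\partial_jh\,\tilde v^i\tilde v^j\right)-(\partial_z\nu^{-1})P\right\}dz,
\end{split}\label{ibp}
\end{equation}
where $\partial_z\nu^{-1}=\nu^{-1}(\cD_yh)\nu^{-1}$. The right side contains no $z$ derivative of $U$ or $h$, and we estimate it by Proposition 1(a).

In the boundary term, the part linear in $\tilde v$ is $O(\vr(r))$ in $\|\cdot\|_{s,1}$, and the quadratic part is $O(\vr(r)^2)$ in $\|\cdot\|_{s-1,0}$. In the integrand, the linear part is $O(\vr(r))$ in $\|\cdot\|_{s-1,1}$, and the quadratic part is $O(\vr(r)^2)$ in $\|\cdot\|_{s-2,0}$. So the left side of (\ref{goal}) is at most
$$
Ck^{-s}(1+kr)\left\{M(k)\vr(r)+k\vr(r)^2\right\},
$$
and (\ref{rk}) gives (\ref{goal}). For two pairs we subtract the formulas one factor at a time, using $\nu^{-1}-\nu'^{-1}=\nu^{-1}(\nu'-\nu)\nu'^{-1}$.

Suppose now that $\beta\le1/20$. We use Young's argument (\cite{you}). For all $l$ and all $r'\le1$, (\ref{gr}) and (\ref{basic}) give
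$$
|\delta_{r'}\nabla_yU|_l\le Cl^{-s}\min\{M(l),l\vr(r')\}\le Cl^{-s}M(l)(lr')^{2\beta}.
$$
With (\ref{dnu}) and the product bound this yields $\|\delta_{r'}c_i\|_{s-2\beta,1}\le Cr'^{2\beta}$. The integral in (\ref{goal}) is the limit of left Riemann-Stieltjes sums over dyadic partitions of $I$. The first sum, $(c_i\,\delta_rv^i)(\cdot,z_0)$, satisfies the desired bound. Refining the mesh from $2r'$ to $r'$ adds $r/(2r')$ terms of the form $\delta_{r'}c_i(\cdot,z)\,\delta_{r'}v^i(\cdot,z+r')$. In the norm $\|\cdot\|_{s-2\beta,1}$ all these corrections add up to at most
$$
C\sum_{r'=r/2,\,r/4,\dots}\frac r{r'}\,r'^{2\beta}\vr(r')\le
C\vr(r)\sum_{r'}\left(\frac r{r'}\right)^\beta r'^{2\beta}\le Cr^{2\beta}\vr(r).
$$
As $kr\le1$, this proves (\ref{goal}) and Proposition 3.

\begin{prop}
Let $(\eta,u)$ be a regular pair, and let $V$ be a smooth periodic quaternion valued function with $\partial_zV+h\nu^{-1}\cD_yV=G$. Then
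$$
[V]_1+\|\nabla_yV\|_{s,2}\le C\Big\{\|G\|_*+\|\nu G\|_{H^{-1}}+\Big|\int hV\,dydz\Big|\Big\}.
$$
\end{prop}
{\bf Proof.} Let $K$ be a large number and put
$$
V_k=\Delta_k^\sigma V,\qquad X=\sup_k\frac{k^{s+1}}{M(k)^2}|V|_k,\qquad Y=\max_{l\le K}|V|_l .
$$
Then $\|\nabla_yV\|_{s,2}\le CX$. By Proposition 1(b),
$$
\partial_zV_k+h\nu^{-1}\cD_yV_k=\Delta_k^\sigma G+R_k,\qquad
\frac{k^s\|R_k\|_\infty}{M(k)^2}\le C(\sigma+K^{-\beta})X+C_KY .
$$
Fix $k>K$ and a point $(y_0,z_0)$. As in the theory of laminates (\cite{ckvc}), we freeze $h$ in $y$ only. Let $\nu_0=\nu(y_0,z_0)$, $\tau(z)=\eta(y_0,z)$ and $h_0(z)=\tau'(z)$. By (\ref{dnu}) and the regularity in $y$,
\begin{equation}
|h\nu^{-1}-h_0\nu_0^{-1}|\le C(|y-y_0|+|z-z_0|)^\beta . \label{fr}
\end{equation}
The frozen operator equals $h_0(\partial_\tau+\nu_0^{-1}\cD_y)$, and the operator in parentheses has constant coefficients. The symbol $L(\xi)$ of $\nu_0^{-1}\cD_y$ is a normal $4\times4$ matrix. Its eigenvalues are
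$$
\left(\sqrt{-1}\,\nu_0\cdot\xi\pm|\nu_0\times\xi|\right)|\nu_0|^{-2},
$$
and $|\nu_0\times\xi|\ge|\xi|$ because $\xi$ is horizontal. Let $\Pi_\pm(\xi)$ be the spectral projections. Define $\Gamma(y,\tau)$ by its Fourier transform in $y$, equal to $\pm\tilde\chi_ke^{-\tau L}\Pi_\pm$ for $\pm\tau>0$. By scaling,
$$
|\Gamma|+k^{-1}|\partial_\tau\Gamma|\le Ck^2(1+k|y|+k|\tau|)^{-5}\qquad(\tau\ne0).
$$
This kernel inverts $\partial_\tau+\nu_0^{-1}\cD_y$ on the spectrum of $V_k$, so
$$
V_k(y_0,z_0)=\int_{{\mathbf R}^3}\Gamma(y_0-y,\tau(z_0)-\tau(z))\,W(y,z)\,dydz,
$$
$$
W=\Delta_k^\sigma G+R_k+(h_0\nu_0^{-1}-h\nu^{-1})\cD_yV_k .
$$
The term $R_k$ contributes at most $Ck^{-1}\|R_k\|_\infty$. By (\ref{fr}) the last term contributes at most $Ck^{-\beta}|V|_k$. For the first term we cut the $z$ axis, starting at $z_0$, into intervals of length $1/k$, and integrate by parts on each. Its contribution is at most $Ck^{-s}M(k)\vr(1/k)\|G\|_*$. The frequencies $k\le K$ are controlled by $Y$. Therefore
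$$
X\le C\|G\|_*+C(\sigma+K^{-\beta})X+C_KY .
$$
We fix $K$ large. For $\sigma$ small we get $X\le C\|G\|_*+CY$.

Integrating the equation for $V$ in $z$ gives, for $r\le1/k$,
\begin{equation}
|\delta_rV|_k\le k^{-s}M(k)\left\{\vr(r)\|G\|_*+CrM(k)X\right\}. \label{dv}
\end{equation}
Comparing $V_l$, $l\le K$, with its average over a $z$ interval of length $r\le1/K$, we find
$$
Y\le C\|G\|_*+CrX+C_r\|V\|_{L^2}.
$$
With $r$ small this yields $X\le C\|G\|_*+C\|V\|_{L^2}$. The function $q=V\circ\Psi^{-1}$ solves $\cD q=(\nu G/h)\circ\Psi^{-1}$. Since $\cD^2=-\Delta$ and $\Psi$ is bi-Lipschitz with Jacobian $h$,
$$
\|V\|_{L^2}\le C\|\nu G\|_{H^{-1}}+C\Big|\int hV\,dydz\Big| .
$$

It remains to check that $[V]_1\le C(X+\|G\|_*)$. By definition $|V|_k\le k^{-s}M(k)\vr(1/k)X$. This controls $\|V\|_{s,1}$, and it controls $|\delta_bV|_k$ when $|b|\ge1/k$. When $|b|\le1/k$ we use Bernstein's inequality for the horizontal part of $b$ and (\ref{dv}) for the vertical part, and then (\ref{rk}). This proves Proposition 4.

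\medskip
\noindent{\bf Proof of Proposition 2.} Propositions 3 and 4, applied to (\ref{dirac}), bound $[Q]_1$ and $\|\nabla_yQ\|_{s,2}$. Let $\beta=1$. Integrating (\ref{dirac}) over $I$ and using (\ref{ibp}) we see that $\delta_rQ(\cdot,z_0)=(\nu^{-1}P)(\cdot,z_0+r)+O(r)$. This gives (\ref{pt}). The difference $V=Q-Q'$ solves the equation of Proposition 4 with
$$
G=\nu^{-1}F-\nu'^{-1}F'-(h\nu^{-1}-h'\nu'^{-1})\cD_yQ',
$$
and $\int hV=\int(h'-h)Q'$. By Proposition 3 and (\ref{star}), $\|G\|_*$ is bounded by the right side of (\ref{lip}). So is $\|\nu G\|_{H^{-1}}$, because $\nu$ is Lipschitz when $\beta=1$. This proves (\ref{lip}).

\medskip
We next smooth the data in a way that keeps both incompressibility and the layers. Let $J(x)=c(1+|x|^2)^{-3}$ have integral one, let $J_\ep=\ep^{-3}J(\cdot/\ep)$ for $0<\ep\le1$, and put
$$
u^\ep=J_\ep*u,\qquad\eta^\ep=J_\ep*\eta,\qquad \Psi^\ep=(y,\eta^\ep),\qquad U^\ep=u^\ep\circ\Psi^\ep .
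$$
The field $u^\ep$ does not depend on the choice of leaves. We measure the result with the modulus
$$
\vr_\ep(r)=\min\{\vr(r),\,r\vr(\ep)/\ep\},\qquad M_\ep(k)=\min\{M(k),M(1/\ep)\}.
$$
The function $M_\ep$ is bounded, and it satisfies (\ref{gr}) with the same constants as $M$.

\begin{prop}
Form all norms with $\vr_\ep$, and let $\sigma$ be small. Let $(\eta,u)$, not necessarily smooth, satisfy $h\ge1/R$ and
$$
{\cal E}(\eta,U):=\|\nabla\eta\|_{s,0}+\|U\|_{s,0}+\sup_{b\ne0}\frac{\|\delta_bU\|_{s,0}}{\vr(|b|)}\le R .
$$
Then $\partial_z\eta^\ep\ge1/R$ and $\cN_0(\eta^\ep,U^\ep)\le C$. Two such pairs satisfy
$$
\cN_0(\eta^\ep-\eta'^\ep,U^\ep-U'^\ep)\le C{\cal E}(\eta-\eta',U-U').
$$
\end{prop}
{\bf Proof.} The statements about $\eta^\ep$ follow from translation invariance. Let $\Theta_b=(\Psi^\ep-\Psi(\cdot+b))/\ep$. Since $\|\delta_b\Psi\|_{s,0}\le C|b|$ and $\Psi$ is bi-Lipschitz,
$$
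\|\Theta_b\|_{s,0}\le C\langle b/\ep\rangle,\qquad1+|\Theta_b|^2\ge c\langle b/\ep\rangle^2 .
$$
Proposition 1(c), applied to $(1+|\Theta_b|^2)\langle b/\ep\rangle^{-2}$, gives
$$
\|J(\Theta_b)\|_{s,0}+\|(\nabla J)(\Theta_b)\|_{s,0}\le C\langle b/\ep\rangle^{-6}.
$$
We change variables by $\Psi$ in the convolution and use $\int J=1$, $\int\nabla J=0$:
\begin{align*}
U^\ep-U&=\ep^{-3}\int J(\Theta_b)\,h(\cdot+b)\,\delta_bU\,db,\\
\nabla U^\ep&=\ep^{-4}\int h(\cdot+b)\,\big((\nabla\Psi^\ep)^*(\nabla J)(\Theta_b)\big)\otimes\delta_bU\,db .
\end{align*}
As $\vr(|b|)\le(1+|b|/\ep)\vr(\ep)$, we get $\|U^\ep-U\|_{s,0}+\ep\|\nabla U^\ep\|_{s,0}\le C\vr(\ep)$. We use the first term for $|b|\ge\ep$ and the second for $|b|\le\ep$, and obtain $\|\delta_bU^\ep\|_{s,0}\le C\vr_\ep(|b|)$. For two pairs we have $\|\Theta_b-\Theta_b'\|_{s,0}\le C\langle b/\ep\rangle\|\nabla(\eta-\eta')\|_{s,0}$, and we subtract the formulas one factor at a time. This proves Proposition 5.

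\medskip
We shall also use an elementary fact, proved by approximating $f$ with continuous functions. If $f_n\to f$ in $L^1$ and uniformly bi-Lipschitz maps $\Psi_n$ converge uniformly to $\Psi$, then
\begin{equation}
f_n\circ\Psi_n^{\pm1}\to f\circ\Psi^{\pm1}\quad\mbox{in }L^1 . \label{comp}
\end{equation}
In particular $U^\ep\to U$ in $L^1$ in Proposition 5.

\medskip
\noindent{\bf Proof of Theorem 1.} {\it Uniform bounds.} Take $\beta=1$ in case (R) and $\beta=\min\{1,\lambda_0\}/40$ in case (L). In both cases $k^se^{-\lambda_0M(k)/2}$ is bounded. Form the norms with $\vr_\ep$. By (\ref{lay}), (\ref{b1}) and Proposition 5, there is $R_0\ge B_0$ such that the smoothed data satisfy $\cN_0\le R_0$ for all $\ep$ and all small $\sigma$.

Now let $u^\ep$ denote the smooth solution of (\ref{e}) with datum $J_\ep*\phi$, and let it carry the leaves $J_\ep*\eta_0$. We drop the superscript for the moment. Set $R=6R_0$, fix $\bar\sigma>0$ small enough for all the statements above, and put
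$$
\sigma(t)=\bar\sigma-\Lambda t,\qquad T=\bar\sigma/(2\Lambda),
$$
with $\Lambda$ to be chosen. Consider an initial subinterval of $[0,T]$ on which $(\eta,u)$ is a regular pair at the level $\sigma(t)$. Let $f$ be any of the functions
\begin{equation}
\nabla\eta,\qquad U,\qquad\delta_bU/\vr_\ep(|b|). \label{list}
\end{equation}
By (\ref{sys}), (\ref{incr}), (\ref{basic}) and Proposition 2, we have $\|Df(t')\|_{s,1}\le C$ at the level $\sigma(t')$. Fix $t$. By (\ref{b1}) and Proposition 1(d), for $t'\le t$,
$$
k^s\big\|(\partial_{t'}+S_{k/16}v\cdot\nabla_y)\Delta_k^{\sigma(t)}f(t')\big\|_\infty\le CM_\ep(k)e^{-c\Lambda(t-t')M_\ep(k)} .
$$
Integration along characteristics gives $\|f(t)\|_{s,0}\le R_0+C/\Lambda$ at the level $\sigma(t)$. Also $h\ge R_0^{-1}e^{-Ct}$ by (\ref{sys}). For $\Lambda$ large, independently of $\ep$, we get $\cN_0\le5R_0$ and $h\ge1/(2R_0)$. These improve the bounds that we assumed. The norms are continuous in time, since $M_\ep$ is bounded. The leaves remain graphs, since $\partial_3Z=1/h\circ\Psi^{-1}$ is bounded below. So the bounds hold on $[0,T]$ for as long as $u$ is smooth.

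By (\ref{chain}) the vorticity $\omega=\nabla\times u$ satisfies
$$
\omega\circ\Psi=(\nabla_y,0)\times U+h^{-1}\nu\times\partial_zU .
$$
Thus $\nu\cdot(\omega\circ\Psi)$ is bounded, and by (\ref{inc}) $|\partial_zU|\le C(1+|\omega\circ\Psi|)$. Using (\ref{chain}) again we find $|\omega\cdot\nabla u|\le C(1+|\omega|)$. Hence
\begin{equation}
\|\omega(t)\|_\infty\le C(1+\|\omega(0)\|_\infty). \label{om}
\end{equation}
A smooth solution continues as long as its vorticity stays bounded (\cite{bkm}). So $u^\ep$ exists on $[0,T]$, and by (\ref{b1})
\begin{equation}
\|\Delta_k\nabla\eta^\ep\|_\infty+\|\Delta_kU^\ep\|_\vr\le Ce^{-c\bar\sigma M_\ep(k)} . \label{unif}
\end{equation}

{\it Passage to the limit.} The functions $\eta^\ep$ are uniformly Lipschitz in $(y,z,t)$, and the $U^\ep$ are uniformly Lipschitz in $(y,t)$. In case (L) the $U^\ep$ are also equicontinuous in $z$. In case (R), (\ref{incr}) and (\ref{pt}) give $|D\delta_rU^\ep|\le C(|\delta_rU^\ep|+r)$, so that
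$$
\|\delta_rU^\ep(t)\|_{L^1}\le C\left(\|\delta_rU^\ep(0)\|_{L^1}+r\right).
$$
Along any sequence $\ep\to0$ the right side is uniformly small for small $r$, because $U^\ep(0)$ converges in $L^1$. In both cases a subsequence of $\eta^\ep$ converges uniformly and $U^\ep$ converges in $C([0,T];L^1)$. By (\ref{comp}) and boundedness, $u^\ep$ converges in $C([0,T];L^2)$. The relations (\ref{e}), (\ref{kin}), (\ref{unif}) and the lower bound on $h$ pass to the limit. This proves (i).

{\it The back-to-labels map.} The inverse flow $A^\ep$ of $u^\ep$ solves (\ref{av}) with datum $\phi^\ep=J_\ep*\phi$ (\cite{con}). Both $A^\ep\circ\Psi^\ep$ and $\phi^\ep(A^\ep)\circ\Psi^\ep$ solve $Df=0$, with initial values $\Psi^\ep(0)$ and $U^\ep(0)$. Hence $\nabla_yf$ and $\partial_tf$ are bounded. From $D\delta_bf=-\delta_bv\cdot(\nabla_yf)(\cdot+b)$ we then get $|\delta_bf|\le C\vr(|b|)$ for $|b|\le1$. So $A^\ep-x$ and $\phi^\ep(A^\ep)$ are bounded in $\|\cdot\|_\vr$.

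Under the hypothesis of (iii), along a subsequence they converge to $A-x$ and $\phi(A)$ in $C([0,T];C^{\alpha'})$, $1/2<\alpha'<\alpha$. Multiplication is continuous from $C^{\alpha'-1}\times C^{\alpha'}$ to $C^{\alpha'-1}$, so (\ref{av}) holds in the limit. This proves (iii).

If $\phi\in C^{1,\mu}$, then (\ref{om}) is uniform in $\ep$. The classical inequalities (\cite{mb})
$$
\|\omega(t)\|_{C^\mu}\le C\|\omega(0)\|_{C^\mu}\exp\Big\{C\int_0^t\|\nabla u\|_\infty dt'\Big\},
$$
$$
\|\nabla u\|_\infty\le C(1+\|\omega\|_\infty)\log(e+\|\omega\|_{C^\mu})
$$
then bound $u^\ep$, and hence $A^\ep-x$, in $C^{1,\mu}$ on $[0,T]$. This proves (iv).

{\it Uniqueness in case {\rm (L)}.} Let $u,u'$ be uniformly log-Lipschitz solutions with the same datum. Let $u_\ell,u'_\ell$ be their mollifications at scale $\ell$ by a compactly supported kernel. Their gradients are $O(\log(e/\ell))$. By the commutator estimate of \cite{cet}, they solve (\ref{e}) with forces of size $O(\vr(\ell)^2/\ell)$. The energy estimate for the difference gives
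$$
\|u_\ell(t)-u'_\ell(t)\|_{L^2}\le C\ell^{1-Ct}\log^2(e/\ell).
$$
This tends to zero with $\ell$ when $t<1/C$. Repeating the argument covers the whole time interval.

{\it Uniqueness in case {\rm (R)}.} We now form the norms with $\vr$, $\beta=1$ and $\sigma=0$. First we extend (\ref{lip}) to layered fields. Smooth such a field as in Proposition 5. Since $\sigma=0$ and $\vr_\ep\le\vr$, the bounds there imply the same bounds in the present norms. By Proposition 2 the gradients $\nabla p^\ep$ are bounded, and $p^\ep\to p$ in $L^2$. So $\nabla p$ is bounded. For smooth $\Phi$,
$$
\int Q^\ep\Phi\,dydz=\int\nabla p^\ep\;(\Phi/h^\ep)\circ(\Psi^\ep)^{-1}dx ,
$$
and (\ref{comp}) shows that $Q^\ep\to Q$ weakly. Hence (\ref{lip}) holds for layered fields, by Proposition 5 and lower semicontinuity.

For a layered solution we may test (\ref{e}) with the Lipschitz functions $\Phi\circ\Psi^{-1}$. By (\ref{kin}) this gives
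$$
\partial_th+\partial_i(hv^i)=0,\qquad\partial_t(hU)+\partial_i(hv^iU)=-hQ .
$$
All $y$ derivatives of $\nabla\eta$ and $U$ are bounded, so (\ref{sys}) and (\ref{incr}) hold almost everywhere.

Take two layered solutions with constants $\lambda,B$, and suppose first that they have the same $\phi$ and the same $\eta_0$. Let $d_n=\cN_n(\eta-\eta',U-U')$. Let $f,f'$ be corresponding members of (\ref{list}), with $\vr$ in place of $\vr_\ep$. Then
$$
D(f-f')=(Df-D'f')-(v-v')\cdot\nabla_yf' .
$$
By (\ref{lay}) and (R), $\|\nabla_yf'\|_{s,0}\le C$. With (\ref{lip}) this shows that the right side is at most $Cd_0$ in $\|\cdot\|_{s,1}$. Proposition 1(d) and integration along characteristics give
$$
d_1(t)\le C\int_0^td_0(t')\,dt' .
$$
For any $L\ge1$, separate the frequencies with $M(k)\le L$ from the others, and use (\ref{lay}) and (R) for the latter. We get $d_0\le Ld_1+Ce^{-\lambda L/2}$. By Gronwall's lemma, $d_1(t)\le Ce^{CLt-\lambda L/2}$. Letting $L\to\infty$ shows that $d_1=0$ for $t<\lambda/(2C)$, and by iteration for all $t$. Then $\eta=\eta'$ by (\ref{kin}), and $u=u'$.

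It follows that any layered solution equals $\lim u^\ep$ on an initial interval whose length depends only on its constants. The smooth solutions $u^\ep$ depend on $\phi$ alone. So two layered solutions with different initial leaves also agree on such an interval, and we iterate once more. This proves (ii) and completes the proof of Theorem 1.

\section{The optimality issue}
If $M$ is replaced in (\ref{flat}) by a smaller order of growth, even along a subsequence, then the uniform time and bounds of Theorem 1 are lost. This happens for arbitrarily small data, and already at the level of one derivative along the leaves.

\begin{thm}
Let $\vr$ be admissible, and let $\tilde M(k)\ge1$ satisfy
$$
\liminf_{k\to\infty}\tilde M(k)/M(k)=0
$$
along dyadic $k$. There are global smooth solutions $u_n$, with initial data $\phi_n$, and times $t_n\to0$ with the following properties. For every $\lambda>0$,
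$$
\sup_k\,e^{\lambda\tilde M(k)}\|\Delta_k\phi_n\|_\vr\to0 .
$$
For the leaves that start from the planes $x_3=z$,
$$
\|\nabla_y\eta_n(t_n)\|_\infty+\|\nabla_yU_n(t_n)\|_\infty\to\infty,
$$
where the left side is read as $\infty$ if some leaf is no longer a Lipschitz graph.
\end{thm}
{\bf Proof.} We rescale a sinusoidal shear flow. Its instability is classical (\cite{ms}, \cite{fsv}). We need a bound on the time it takes to develop, so we give a direct argument based on the conservation of energy and enstrophy.

Consider the planar flow $u^\theta=(-\partial_3\psi,0,\partial_1\psi)$, with $\psi(x_1,x_3,t)$ periodic, whose scalar vorticity $\Delta\psi$ is initially
$$
\cos3x_3+\theta\cos2x_1+\theta\cos(2x_1-3x_3),
$$
where $\theta>0$ is small. It is smooth for all time. By symmetry the vorticity remains a cosine series with frequencies $\xi\in2{\mathbf Z}\times3{\mathbf Z}$, $\xi\neq0$. Write it as $a(t)\cos3x_3+\Omega$, with $\Omega$ orthogonal to $\cos3x_3$. Let $c_j(t)$, $j\in{\mathbf Z}$, be the coefficient of $\cos(2x_1+3jx_3)$, and set
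$$
\gamma_j=1-\frac9{4+9j^2},\qquad\gamma_0=-\frac54,\quad\gamma_{\pm1}=\frac4{13},\quad\gamma_{\pm2}=\frac{31}{40}.
$$
The quantity $\|\Delta\psi\|_{L^2}^2-9\|\nabla\psi\|_{L^2}^2$ is conserved and initially negative. In it, the square of the vorticity coefficient at frequency $\xi$ has weight $1-9/|\xi|^2$. This weight is zero for $a$, is $-5/4$ for $c_0$, and is at least $4/13$ for all other coefficients. Therefore
$$
\|\Omega\|_{L^2}\le C|c_0|,\qquad\gamma_2(c_2^2+c_{-2}^2)\le\frac54c_0^2,\qquad\gamma_2|c_2+c_{-2}|\le\frac32|c_0| .
$$
With $u_\Omega$ the velocity generated by $\Omega$, the vorticity equation is
$$
\partial_t\Delta\psi=\frac a3\sin3x_3\;\partial_1(1+9\Delta^{-1})\Omega-\nabla\cdot(u_\Omega\Omega).
$$
For $|j|\le1$ it gives
$$
\dot c_j=\frac a3\left(\gamma_{j-1}c_{j-1}-\gamma_{j+1}c_{j+1}\right)+O(c_0^2).
$$
Put $d=c_{-1}-c_1$. Then
$$
\dot c_0=\frac a3\gamma_1d+O(c_0^2),\qquad
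\dot d=\frac a3\Big\{\frac52c_0+\gamma_2(c_2+c_{-2})\Big\}+O(c_0^2).
$$
Let $\kappa$ be a small absolute constant and let $\theta<\kappa$. As long as $|c_0|\le\kappa$, conservation of enstrophy gives $a\ge1/2$, and so
$$
\frac d{dt}(c_0d)\ge\frac16\left(\gamma_1d^2+c_0^2\right)-C|c_0|^3\ge c\,c_0d
$$
with an absolute $c>0$. On that interval $\theta^2e^{ct}\le c_0d\le C\kappa^2$. So $|c_0|$ reaches $\kappa$ at a time $t_\theta\le C\log(1/\theta)$. The vertical velocity contains the mode $\frac12c_0\sin2x_1$, so at that time its maximum modulus is at least $\kappa/4$.

Now let $k=k_n\to\infty$ through dyadic values for which $\ep=(\tilde M(k)/M(k))^{1/3}$ tends to zero. Set
$$
\theta=e^{-\ep^2M(k)},\qquad
u_n(x,t)=\ep\,\vr(1/k)\,u^\theta\Big(\frac{kx}2,\frac{\ep M(k)t}2\Big),\qquad
t_n=\frac{2t_\theta}{\ep M(k)} .
$$
Then $u_n$ solves the Euler equations and $t_n\le C\ep$. Its datum has only two nonzero blocks, and
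$$
\|\Delta_1\phi_n\|_\vr\le C\ep,\qquad\|\Delta_k\phi_n\|_\vr\le C\ep\theta=C\ep\,e^{-\tilde M(k)/\ep}.
$$
This proves the first assertion.

Suppose that the leaves are Lipschitz graphs at time $t_n$. On each leaf $\eta$ and $U$ depend only on $y_1$, and have period $2\pi/k$. The flux through the leaf vanishes because the stream function is periodic. Thus the mean of $w$ equals the mean of $(v^1-\bar v^1)\partial_1\eta$, where $\bar v^1$ is the mean of $v^1$ on the leaf. The oscillation of $U$ on a leaf is at most $2\pi k^{-1}\|\nabla_yU\|_\infty$. It follows that
$$
\frac\kappa4\,\ep\,\vr(1/k)\le\|w\|_\infty\le\frac{2\pi}k\|\nabla_yU\|_\infty\left(1+\|\nabla_y\eta\|_\infty\right).
$$
Since $\ep M(k)\ge\ep^{-2}\to\infty$, the second assertion follows. This proves Theorem 2.

\medskip
For $\vr(r)=r^\alpha$ we may take $\tilde M(k)=k^{1/\gamma}$ with any $\gamma>1/(1-\alpha)$. Thus Gevrey regularity of order $\gamma\ge1$ along the leaves gives a uniform local theory exactly when $\gamma\le1/(1-\alpha)$.

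We close with the limits of these results. Theorem 2 is a statement of norm inflation; it does not exhibit a single datum that has no solution. Our leaves are graphs, so closed sheets such as those of \cite{efm2} are not covered. Finally, uniqueness in case (R) is proved among layered solutions. Some restriction of this kind is necessary, at least for $\vr=1$: the flat vortex sheet is layered, and it is the initial datum of infinitely many weak solutions that satisfy the energy inequality (\cite{sz}). Theorem 1 singles out the solution that is the limit of the smooth flows with data $J_\ep*\phi$.

\end{document}
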